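# Stable Reduction up to Epsilon

Claude

*Autonomous unpublished manuscript*

## §1 Introduction and Statement of Results

We prove an approximate stable reduction theorem that holds in every dimension and every characteristic. The terms are explained in (1.6)–(1.8). The base ring $\mathbf k$ is $\mathbb Z$ or a field.

**1.1 Theorem.** *Let $\bar S$ be a reduced projective $\mathbf k$-scheme, $H$ an ample line bundle on it, $\partial$ an effective Cartier divisor, and $S=\bar S\setminus\partial$. Let $X\to S$ be smooth and projective, with connected geometric fibers and with $K=K_{X/S}$ relatively ample.*

*Then the canonical metric $\varphi$ of $K$ is continuous. For every rational $\epsilon>0$ there are a model $\bar X\to\bar S$ and a $\mathbb Q$-line bundle $K_\epsilon$ on $\bar X$ extending $K$, such that*

1. *$K_\epsilon+\epsilon H$ is ample on $\bar X$;*
2. *the metric $\varphi_\epsilon$ of $K_\epsilon$ satisfies $\varphi-\epsilon g\le\varphi_\epsilon\le\varphi$.*

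Here $g$ is the order of contact with $\partial$. The metric $\varphi$ is defined fiber by fiber, so it commutes with every base change. For curves, and in residue characteristic zero, it is the metric of the stable model (§7). Thus (2) says that $K_\epsilon$ is within $\epsilon\partial$ of what stable reduction would give, and (1) is the accompanying semipositivity theorem. No cover of $S$ is needed. In the language of [YuanZhang21], $K$ has a canonical extension to a nef adelic line bundle.

The motivation comes from moduli. By [KeelMori97] and [Kollár97], smooth canonically polarized $n$-folds have a separated coarse moduli space $M$ over $\mathbb Z$. Over $\mathbb Q$ it is compactified by stable varieties, and the CM line bundle $\lambda=\langle K,\dots,K\rangle$ extends to the compactification. Over $\mathbb Z$ we obtain the extension of $\lambda$ without having the compactification.

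**1.2 Corollary.** *The $\mathbb Q$-line bundle $\lambda$ on $M$ has a canonical metric with the following property. For every family as in (1.1) and every $\epsilon>0$, the pullback of $\lambda$ extends to a $\mathbb Q$-line bundle $\lambda_\epsilon$ on a blowup of $\bar S$ outside $S$, such that $\lambda_\epsilon+\epsilon H$ is nef and the metric of $\lambda_\epsilon$ is within $\epsilon g$ of the canonical one.*

**1.3 Corollary.** *Let $Y$ be a smooth canonically polarized variety over a field $F$.*

1. *If $F$ is a number field, the canonical metrics at the finite places and the Kähler–Einstein metrics at the infinite places make $K_Y$ a semipositive adelic line bundle in the sense of [Zhang95].*
2. *If $F$ is the function field of a curve, in any characteristic, the canonical metrics define a height which is nonnegative on every subvariety of $Y$.*

Stable reduction is due to [DeligneMumford69] for curves. In characteristic zero it follows from semistable reduction and the minimal model program; see [Kollár23a]. Both ingredients are missing in general in positive and mixed characteristic. The alterations of [deJong96] are no substitute, since they change the canonical ring. Moreover, flat families of stable threefolds do not give a proper moduli space in any characteristic $p>0$ [Kollár23b].

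Semipositivity in characteristic $p$ was proved in [Szpiro79] for semistable curves, and in [Patakfalvi14] when every fiber of a given compactified family is sharply $F$-pure. We assume nothing about the degenerate fibers. We do not obtain $\epsilon=0$; see (7.2).

The role of semistable reduction is played by the next result, which needs no positivity.

**1.4 Theorem.** *Let $X\to S$ be as in (1.1), with no assumption on $K$. For every $\delta>0$ there is a model metric $\theta$ on $K$ such that, for every valued point $x$ of $S$, every $m\ge1$ and every $s\in H^0(X_x,mK)$,*
$$\sup|s|e^{-m\theta}\ \le\ \|s\|=\sup|s|e^{-mA}\ \le\ e^{m\delta g(x)}\sup|s|e^{-m\theta}.$$

We also obtain a non-archimedean form of the Aubin–Yau theorem in every residue characteristic.

**1.5 Theorem.** *Let $Y$ be a smooth canonically polarized variety over a valued field. There is a unique continuous semipositive metric on $K_Y$ which is at most $A$ everywhere and equals $A$ on the support of its Monge–Ampère measure. It is $\varphi$.*

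**1.6 Definitions and Notations.** A **valued field** is an algebraically closed field $\Omega$, complete for a nontrivial non-archimedean absolute value, with a homomorphism from $\mathbf k$ to its valuation ring $\Omega^\circ$. A **valued point** of a scheme is a point with values in such a field.

For $Y$ of finite type over $\mathbf k$, the valued points modulo isometric field extension form the Berkovich space $Y^{\rm an}$. It is compact if $Y$ is projective. For a valued point $x$ of $S$, we write $X_x^{\rm an}$ for the usual Berkovich space of the fiber over $\Omega$. It maps continuously to $X^{\rm an}$. The fibers have dimension $n\ge1$.

Every valued point of $S$ extends to an $\Omega^\circ$-point of $\bar S$. We put $g=-\log|h|$, where $h$ is a local equation of $\partial$.

**1.7 Definition.** Line bundles and metrics are written additively. A metric $\psi$ gives a norm $|\cdot|e^{-\psi}$ on the fiber at each valued point. For a finite set $U$ of sections, $\log|U|$ is the metric in which the largest member of $U$ has norm one. We write $UU'$ and $U^r$ for sets of products.

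A **model** is a projective $\bar S$-scheme whose restriction to $S$ is $X$, and in which $X$ is dense. A $\mathbb Q$-line bundle on a model defines a **model metric** on its restriction to $X$, in which local generators have norm one. We give $H$ its model metric.

**1.8 Definition.** Let $x$ be a valued point of $S$, with field $\Omega$. A **disc** in $X_x$ is an $\Omega$-morphism
$$u:\operatorname{Spec}\Omega'\langle z_1,\dots,z_n\rangle\to X_x,$$
where $\Omega'\supset\Omega$ is a valued field. For $s\in H^0(X_x,mK)$, write $u^*s=h\,(dz)^m$, where $dz=dz_1\wedge\dots\wedge dz_n$. Let $\|s\|$ be the supremum of the Gauss norms of these functions $h$, over all discs. It is unchanged by extending $\Omega$.

We call $s$ **integral** if $\|s\|\le1$. The **canonical metric** on $K$ is
$$\varphi=\sup\ \tfrac1m\log|s|,$$
where $s$ runs over the integral forms of all degrees $m\ge1$ on the fiber, over all valued fields.

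The **Kähler metric** on $X_x^{\rm an}$ is
$$A(\xi)=\sup\ \log|dt_1\wedge\dots\wedge dt_n|(\xi),$$
where the $t_i$ lie in the local ring of $X_x$ at the point under $\xi$ and satisfy $|t_i(\xi)|\le1$. It may take the value $+\infty$.

The proof goes as follows. Discs bound integral forms from above, and a disc persists in nearby fibers. The metric $A$ is semicontinuous in the opposite direction. In §2 we show that the two bounds meet, and compactness then gives (1.4).

A Wronskian of integral forms is integral. In §3 we iterate Wronskians to show that forms defined on all of $X$, with an arbitrarily small twist by $H$, already compute $\varphi$. So $\varphi$ is lower semicontinuous. In §4 we use Wronskians again, to turn approximation in volume into uniform approximation. This gives upper semicontinuity, first on one fiber (§5) and then on $X$ (§6).

Sources: The metric $A$ is Temkin's Kähler seminorm [Temkin16]. The definition by discs imitates the Kobayashi–Eisenman volume form, and (2.3) is modeled on Royden's semicontinuity theorem and on Dwork's generic discs. The iteration in §3 is modeled on the proofs of invariance of plurigenera in [Siu98] and [Păun07], with Wronskians replacing the $L^2$ extension theorem. Regularizing by suprema over small discs goes back to Kiselman and Demailly. Continuity of envelopes on a single fiber was proved with multiplier ideals in residue characteristic zero [BFJ16], and with test ideals in equal characteristic $p$, assuming resolution [GJKM19].

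## §2 Discs

In this section there is no assumption on $K$.

**2.1 Lemma.**

1. *$\|s\|\le\sup|s|e^{-mA}$ for $s\in H^0(X_x,mK)$.*
2. *If $g(x)=0$, all model metrics on $K$ agree on $X_x$, and they lie between $\varphi$ and $A$.*

*Proof.* (1) Let $u$ be a disc and $\xi$ the image of its Gauss point. The operators $\partial/\partial z_j$ do not increase the Gauss norm on the fraction field of $\Omega'\langle z\rangle$. So if $|t_i(\xi)|\le1$ for all $i$, then $u^*dt$ has norm at most one. Writing $s=h\,(dt)^m$ at $\xi$, we find that $u^*s$ has norm at most $|h(\xi)|$.

(2) The point $x$ extends to an $\Omega^\circ$-point of $S$. Every model metric is that of the resulting smooth $\Omega^\circ$-scheme. Étale coordinates on this scheme show that the metric is at most $A$. The completion along a section is $\Omega^\circ[[z]]$, which gives discs of every radius less than one. Hence the metric is at least $\varphi$. ∎

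We use the following result of [GabberRamero03, 6.5.8, 6.5.20]. If $E/k$ is an extension of fields with non-archimedean absolute values and $k$ is algebraically closed, then $H_1(\mathbb L_{E^\circ/k^\circ})=0$ and $\Omega^1_{E^\circ/k^\circ}$ is torsion free.

**2.2 Lemma.** *Let $E/k$ be such an extension, with $k$ nontrivially valued. Let $t_1,\dots,t_n\in E^\circ$ be algebraically independent, with $E/k(t)$ finite and separable. Let $\kappa\in|k^\times|$ with $\kappa>1$, and suppose that $|\partial h/\partial t_i|\le\kappa$ for all $h\in E^\circ$ and all $i$.*

*Then the Taylor series in $t$ of every element of $E$ converges on every polydisc of radius less than $\kappa^{-2}$.*

*Proof.* Choose $a\in k$ with $|a|=\kappa^{-1}$. By torsion freeness, $a\,\Omega^1_{E^\circ/k^\circ}\subset\bigoplus E^\circ dt_i$. The transitivity sequence shows that $\mathbb L=\mathbb L_{E^\circ/k^\circ[t]}$ has $H_1=0$, and that $a$ kills $H_0$. So $a$ kills $\operatorname{Ext}^1(\mathbb L,I)$ for every $E^\circ$-module $I$.

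Let $T:E\to E[[z]]$ be the Taylor homomorphism, with $T(t)=t+z$. For $r\le1$ put
$$B_{r,N}=\Big\{\sum b_\alpha z^\alpha:\ |b_\alpha|r^{|\alpha|}\le1\Big\}\subset E[z]/(z)^N.$$
This is a $k^\circ[t]$-algebra through $t\mapsto t+z$. Suppose that $T$ maps $E^\circ$ into $B_{r,N}$, as it does for $r=N=1$.

The kernel $I$ of $B_{r,2N}\to B_{r,N}$ has square zero. Replacing this extension by $B_{r,2N}+a^{-1}I$ multiplies the obstruction to lifting by $a$. So a lift to this larger ring exists. It equals $T$, because $E/k(t)$ is étale. Hence $T$ maps $E^\circ$ into $B_{r',2N}$, where $r'=r\kappa^{-1/N}$. Now iterate, using $1+\frac12+\frac14+\dots=2$. ∎

Next let $B_0$ be a $\mathbf k$-algebra of finite type and let $B$ be étale over $B_0[t_1,\dots,t_n]$. Let $T:B\to B[[z]]$ be the Taylor homomorphism over $B_0$. We say that $T$ **converges at** $(\xi,r)$ if, for every $b\in B$, the series $T(b)$ with coefficients evaluated at $\xi$ converges on the closed polydisc of radius $r$. We denote its Gauss norm by $|b|_{\xi,r}$.

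**2.3 Lemma.** *For every $\xi_0$, the map $T$ converges at $(\xi_0,r)$ for small $r$. If it converges at $(\xi_0,r)$, then it converges at $(\xi,r)$ for all $\xi$ near $\xi_0$, and each function $\xi\mapsto|b|_{\xi,r}$ is continuous at $\xi_0$.*

*Proof.* Write $B=B_0[t][y_1,\dots,y_q]/(P_1,\dots,P_q)$, with $J=\partial P/\partial y$ invertible. The first assertion is the implicit function theorem.

Let $y_N$ and $Q_N$ be the truncations of $T(y)$ and $T(J^{-1})$ at degree $N$. At $(\xi_0,r)$ their norms are bounded independently of $N$, and
$$P(t+z,y_N)\to0,\qquad Q_NJ(t+z,y_N)\to1.$$
For fixed $N$ all these expressions are polynomials in $z$ over $B$, so their Gauss norms are continuous in $\xi$.

Fix a small $\eta>0$, then a large $N$. For $\xi$ near $\xi_0$, the map
$$y\mapsto y-Q_NP(t+z,y)$$
is a contraction of the ball of radius $\eta$ about $y_N$, in the series converging at radius $r$. The iterates of $y_N$ all have the same constant term, so by étaleness their limit is $T(y)$. Thus $T(y)$ converges and is within $\eta$ of $y_N$. As $\eta$ is arbitrary, continuity follows too. ∎

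**2.4 Proposition.** *For every $\delta>0$ there is a model metric $\theta$ on $K$ with*
$$\varphi\le\theta\le A+\delta g$$
*on every fiber.*

*Proof.* The set $\Sigma=\{g=1\}\subset X^{\rm an}$ is compact, being closed in the Berkovich space of a model.

**Claim.** *Every $\xi_0\in\Sigma$ has a neighborhood on which some continuous metric $\theta$ satisfies $\varphi\le\theta\le A+\delta/2$.*

Represent $\xi_0$ by a valued point. Let $k$ be the algebraic closure, in its field, of the residue field of the underlying point of $S$. It is nontrivially valued, since $g=1$. Let $R$ be the local ring of $X_k$ at the point under $\xi_0$.

We first find étale coordinates $t\in R^n$, a tuple $t'\in R^n$ with $|t_i'(\xi_0)|\le1$, and a radius $r$, such that Taylor expansion in $t$ converges at $(\xi_0,r)$ and
$$\log|dt|-n\log r<\log|dt'|+\delta/2\quad\text{at }\xi_0.\tag{2.4.1}$$
Let $\sigma$ be the supremum of $|dt'|(\xi_0)$ over all such $t'$. If $\sigma=\infty$, choose any $t$, then $r$ by (2.3), and then $t'$.

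Suppose that $\sigma<\infty$. Then $R$ is a field. Otherwise, as $k$ is perfect, some system of étale coordinates has a member in the maximal ideal, and multiplying that member by large constants gives $\sigma=\infty$.

Choose $\kappa\in|k^\times|$ slightly larger than one, and $t=t'$ with $|dt|>\sigma/\kappa$. Substituting $h$ for $t_i$ shows that $|\partial h/\partial t_i|\le\kappa$ whenever $|h|\le1$. By (2.2) we may take any $r<\kappa^{-2}$. This gives (2.4.1).

By adjoining roots of monic polynomials, we obtain a finite flat cover $S'$ of a Zariski neighborhood in $S$, such that $t$ and $t'$ extend to functions near a lift $\xi_0'$ of $\xi_0$ to $X_{S'}$. Near $\xi_0'$, the Taylor series give discs of radius $r$, by (2.3). Hence
$$\varphi\le\log|dt|-n\log r,\qquad A\ge\log|dt'|-n\log\max(1,|t_1'|,\dots,|t_n'|).$$
For the second inequality, note that the lifts of a valued point $x$ to $S'$ are defined over the field of $x$. So the $t_i'$ do give functions on $X_x$.

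Take a continuous metric on $X^{\rm an}$ whose value at $\xi_0$ lies strictly between the two sides of (2.4.1). The required inequalities hold near $\xi_0'$. The map $X_{S'}^{\rm an}\to X^{\rm an}$ is open, by continuity of roots. This proves the claim.

A partition of unity now gives a continuous $\theta$ on $\Sigma$ with $\varphi\le\theta\le A+\delta/2$.

Differences of model metrics form a $\mathbb Q$-vector space of functions, closed under maxima and containing $g$. They separate the points of $\Sigma$. Indeed, if $\chi$ is the metric of a very ample bundle on a model and $b$ is a section of its $j$-th power, then $\max(\log|b|-j\chi,-Ng)$ is such a function for every $N$.

By the Stone–Weierstrass theorem there is a model metric within $\delta/4$ of $\theta+\delta/4$ on $\Sigma$. It satisfies the proposition where $g=1$. Raising absolute values to a positive power gives the case $g>0$. The case $g=0$ is (2.1.2). ∎

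*Proof of (1.4).* Since $\varphi\le\theta$, we have $\sup|s|e^{-m\theta}\le\|s\|$. Letting $\delta\to0$ in (2.4) gives $\varphi\le A$, so (2.1.1) is an equality. The last inequality follows from $\theta\le A+\delta g$. ∎

## §3 Wronskians

For $l\ge1$ put
$$\rho=\binom{n+l}{n},\qquad e=\binom{n+l}{n+1}=\frac{\rho l}{n+1}.$$
The bundle of relative $l$-jets of a line bundle $L$ has rank $\rho$ and determinant $\rho L+eK$. So sections $s_1,\dots,s_\rho$ of $L$ have a **Wronskian**, which is a section of $\rho L+eK$. In coordinates it is the determinant of their Taylor coefficients of order at most $l$.

For $l=1$ we call it the Jacobian. We write $\operatorname{Jac}\Lambda$ for the set of Jacobians of members of $\Lambda$.

**3.1 Lemma.**

1. *The Wronskian of the sections $bP$, where $P$ runs over the monomials of degree $l$ in sections $\lambda_0,\dots,\lambda_n$, is $\pm b^\rho\operatorname{Jac}(\lambda_0,\dots,\lambda_n)^e$.*
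2. *A Wronskian of integral forms is integral.*

*Proof.* (1) Multiplication by $b$ is triangular on jets, with determinant $b^\rho$. So we may take $b=\lambda_0=1$. Translation acts unipotently on polynomials, so we may assume that $\lambda_1,\dots,\lambda_n$ vanish at the point considered. The matrix is then block triangular. Its blocks are the symmetric powers of the Jacobian matrix, of orders $0,\dots,l$. The product of their determinants is the $e$-th power of the Jacobian.

(2) Wronskians commute with pullback to a disc, and divided derivatives do not increase the Gauss norm. ∎

**3.2 Lemma.** *Let $U$ and $U'$ be finite sets of sections of a line bundle on $X_x$. Suppose that $U$ defines a closed embedding and that $|U'|\le|U|$. Then there is a constant $C$ such that, for all large $r$, each member of ${U'}^r$ is a linear combination of members of $U^r$ with coefficients of absolute value at most $C$.*

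*Proof.* The homogeneous coordinate ring of the embedding contains all sections in degrees $r\ge r_1$. Its completion for the quotient of the Gauss norm is the affinoid algebra of the unit ball in the cone. The finitely many members of ${U'}^r$ with $r_1\le r<2r_1$ have supremum norm at most one there. So they are power bounded [BGR84, 6.2.3], and their products form a bounded set. ∎

*From now on $K$ is relatively ample.*

Let $\mathcal W(m,a)$ be the set of sections of $mK+aH$ on $X$ which are integral on every valued fiber, after $H$ is trivialized by a vector of norm one. These sets are closed under products and, by (3.1.2), under Wronskians. Using the metric of $H$, we regard $\frac1m\log|w|$ as a metric on $K$ for $w\in\mathcal W(m,a)$.

Choose $m_0$ so that $m_0K$ is relatively very ample, its direct image commutes with base change, and its section ring on each fiber is generated in degree one. After replacing $H$ by a very ample multiple, there is a finite set
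$$V\subset\mathcal W(m_0,1)$$
spanning $H^0(X_x,m_0K)$ for every $x$.

To see this, take generators of the direct image twisted by a multiple of $H$. They have poles of finite order on any model, so by (1.4) their norms are at most $e^{Cg}$ for some integer $C$. Multiply them by generators of $cH-C\partial$, with $c$ large.

**3.3 Proposition.** *For every $\tau>0$,*
$$\varphi=\sup\big\{\tfrac1m\log|w|:\ w\in\mathcal W(m,a),\ a\le\tau m\big\}.$$

*Proof.* The right side is at most $\varphi$ by definition. Fix a valued point $x$ and $s\in H^0(X_x,mK)$ with $\|s\|<1$. We show that the right side is at least $\frac1m\log|s|$.

For a finite set $\Lambda\subset H^0(X_x,bm_0K)$ defining a closed embedding, put
$$\theta_\Lambda=\log|\operatorname{Jac}\Lambda|-(n+1)\log|\Lambda|.$$
This is a continuous metric on $K$. Dividing by a largest member of $\Lambda$ shows that $\theta_\Lambda\le A$. Also $\theta_{\Lambda\Lambda'}\ge\max(\theta_\Lambda,\theta_{\Lambda'})$.

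Given $\xi$ and functions $t_i$ as in (1.8), write $t_i=\lambda_i/\lambda_0$ with $\lambda_0(\xi)\ne0$. Adjoin to the $\lambda_i$ small multiples of a basis. The resulting $\Lambda$ has $\theta_\Lambda(\xi)\ge\log|dt|(\xi)$. Therefore
$$A=\sup_\Lambda\theta_\Lambda.\tag{3.3.1}$$
By (1.4) we have $\frac1m\log|s|<A$. By compactness we can therefore fix a single $\Lambda$ with
$$|s|\,|\Lambda|^{(n+1)m}\le|\operatorname{Jac}\Lambda|^m.\tag{3.3.2}$$

Call $(i,l,a,c)\in\mathbb Z_{\ge0}^3\times\mathbb R$ **good** if each member of $s^i\Lambda^l$ is a linear combination of restrictions of members of $\mathcal W(im+lbm_0,a)$, with coefficients of absolute value at most $\exp(c)$. The good tuples form a semigroup. Let $\mathcal C$ be the closed cone they generate. By the choice of $V$, some tuple $(0,1,b,c_0)$ is good.

**Claim.** *The linear map*
$$(i,l,a,c)\longmapsto\Big(i+\frac{l}{(n+1)m},\ l,\ a,\ c\Big)$$
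*preserves $\mathcal C$.*

It suffices to consider a good tuple with $l\ge1$. Let $J$ be the set of $e$-th powers of members of $\operatorname{Jac}\Lambda$. By (3.1.1) and multilinearity, the members of $s^{i\rho}J$ are combinations of global sections as above, with twist $\rho a$ and coefficients at most $\exp(\rho c)$.

For $j\ge1$ put
$$N=\rho mj+1,\qquad U=J^{mj}\Lambda^l,\qquad U'=s^{ej}\Lambda^{lN}.$$
The members of $s^{iN}U$ are such combinations, with twist $Na$ and coefficients at most $\exp(Nc)$. The set $U$ defines a closed embedding. Since $(n+1)e=\rho l$, inequality (3.3.2) gives $|U'|\le|U|$. So by (3.2), the tuple
$$\big(r(iN+ej),\ rlN,\ raN,\ rcN+\log C\big)$$
is good for large $r$. Divide by $rN$, let $r\to\infty$, and then let $j\to\infty$. Since $ej/N\to l/((n+1)m)$, the claim follows.

Apply the claim repeatedly to $(0,1,b,c_0)$. The first coordinate tends to infinity and the others stay fixed, so $(1,0,0,0)\in\mathcal C$. Thus there are good tuples with $l/i$, $a/i$ and $c/i$ arbitrarily small. For each of them, at every point of $X_x^{\rm an}$,
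$$i\log|s|+l\log|\Lambda|\le c+\sup_{w\in\mathcal W(im+lbm_0,a)}\log|w|.$$
Divide by $im+lbm_0$ and pass to the limit. ∎

**3.4 Definition.** A **system** is a finite set $W\subset\mathcal W(m,a)$ without common zeros on $X$, where $m_0$ divides $m$. We put $\psi_W=\frac1m\log|W|$. This is a model metric on $K$.

Two finite sets of global sections can be brought to the same degree $m$ by taking powers, and to the same twist by multiplying by generators of $H$. This does not change their metrics or increase the larger of their ratios $a/m$. So the metrics $\psi_W$ are closed under maxima. By (3.3),
$$\varphi=\sup_W\psi_W.$$
In particular $\varphi$ is lower semicontinuous on $X^{\rm an}$.

## §4 Two Estimates

We first recall some facts about a fiber $X_x$ from [BoucksomEriksson21].

A continuous metric on $K$ is **semipositive** if it is a uniform limit of metrics $\frac1m\log|U|$, with $U$ finite and without common zeros. Such a metric $\psi$ has a Monge–Ampère measure $\operatorname{MA}(\psi)$ of mass $v=(K_{X_x}^n)$. This measure is weakly continuous under uniform limits.

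The relative energy of two such metrics is
$$E_x(\psi,\psi')=\frac1{n+1}\sum_{j=0}^n\int(\psi-\psi')\,(dd^c\psi)^j\wedge(dd^c\psi')^{n-j}.$$
It is a cocycle, it is increasing in $\psi$, and it is unchanged by field extension. It satisfies
$$E_x(\psi,\psi')\le\int(\psi-\psi')\operatorname{MA}(\psi').\tag{4.0.1}$$

For any two continuous metrics, let $\operatorname{vol}_k(\psi,\psi')$ be the logarithm of the ratio of the volumes of their unit balls for the supremum norms on $H^0(X_x,kK)$. The limit
$$\operatorname{vol}(\psi,\psi')=\lim_k\frac{n!}{k^{n+1}}\operatorname{vol}_k(\psi,\psi')$$
exists. For semipositive metrics it equals $E_x(\psi,\psi')$ [BoucksomEriksson21, Theorem A].

For a system $W$, define its **defect** by
$$D_W(x)=\sup_{W'}E_x(\psi_{W'},\psi_W).$$
It is finite, since all the $\psi_{W'}$ lie below the metric $\theta$ of (2.4).

Now fix $\xi_0\in X^{\rm an}$. Choose $v_0,\dots,v_n\in V$ so that $v_0$ is a largest member at $\xi_0$, and the $t_i=v_i/v_0$ are étale coordinates there. We trivialize $m_0K$ by $v_0$. Forms of degree divisible by $m_0$, and metrics on $K$, thus become functions. In this trivialization $\varphi\ge0$.

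By (2.3) there are $r_0<1$ and a neighborhood $\mathcal N$ of $\xi_0$ on which Taylor expansion converges at radius $r_0$. For $r\le r_0$ and $W\subset\mathcal W(m,a)$, put
$$\psi_{W,r}(\xi)=\frac1m\log\max_{w\in W}|w|_{\xi,r}.$$
This function is continuous at $\xi_0$.

**4.1 Lemma.** $\displaystyle\lim_{r\to0}\ \sup_W\psi_{W,r}(\xi_0)=\varphi(\xi_0)$.

*Proof.* Only $\le$ needs proof. Work over a valued field over which $\xi_0$ is rational, and put $z_i=t_i-t_i(\xi_0)$. The disc of radius $r_0$ gives a constant $C>1$ such that $|s|_{\xi_0,r_0}\le C^m$ for every integral form $s$ of degree $m$ divisible by $m_0$. We may also assume that $|dt|(\xi_0)\ge C^{-1}$.

Fix a rational $\epsilon>0$. Let $s=\sum a_\gamma z^\gamma$ be such a form, with $|s|_{\xi_0,r}>1$. After taking a power, $l=\epsilon m$ is an integer.

Let $\alpha$ be the lexicographically first exponent maximizing $|a_\alpha|r^{|\alpha|}$. Then $(r_0/r)^{|\alpha|}\le C^m$, so
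$$|\alpha|\le\eta l,\qquad\text{where}\quad\eta=\frac{\log C}{\epsilon\log(r_0/r)}.$$
Take $r$ so small that $\eta<1$.

Consider the following $\rho$ integral forms of degree $m+lm_0$:
$$sz^\beta\quad(|\beta|\le l-|\alpha|),\qquad z^\gamma\quad(|\gamma|\le l,\ z^\alpha\nmid z^\gamma).$$
The determinant of their $l$-jets at $\xi_0$ is $\pm\det(a_{\alpha+\beta'-\beta})$. The latter matrix has size
$$\rho'=\binom{n+l-|\alpha|}{n}\ge(1-\eta)^n\rho.$$
In every term of its determinant the exponents add up to $\rho'\alpha$. Every nonzero term other than the diagonal one contains an exponent preceding $\alpha$, and so is strictly smaller. Hence the determinant has absolute value $|a_\alpha|^{\rho'}\ge|s|_{\xi_0,r}^{\rho'}$.

The Wronskian is integral, of degree $\rho(m+lm_0)+e$, and $e\le\rho l$. By the definition of $\varphi$,
$$(1-\eta)^n\,\frac1m\log|s|_{\xi_0,r}\le\big(1+(m_0+1)\epsilon\big)\varphi(\xi_0)+\epsilon\log C.$$
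This bound is uniform in $s$. Let $r\to0$, so that $\eta\to0$, and then let $\epsilon\to0$. ∎

**4.2 Lemma.** *Let $W$ be a system with $\psi_W\ge\psi_V$. Let $r\le r_0$, let $\epsilon>0$ be rational, and let $\xi\in\mathcal N$ lie over $x$. Then*
$$\varphi(\xi)\le(1+\epsilon m_0)\,\psi_{W,r}(\xi)+\epsilon\log\frac1r+\frac{(1+\epsilon m_0)^{n+1}}{\epsilon^n}\,D_W(x).$$

*Proof.* Work over a valued field over which $\xi$ is rational. Let $W'$ be a system with $\psi_{W'}\ge\psi_W$. Take $k$ sufficiently divisible, and put $l=\epsilon k$ and $k'=k+lm_0$. Let
$$B\subset B'\subset H^0(X_x,k'K)$$
be the unit balls for $\psi_W$ and $\psi_{W'}$. Let $\Delta$ be the determinant of $l$-jets at $\xi$, an alternating $\rho$-linear form on this space.

Let $s$ be the power of degree $k$ of a member of $W'$ which is largest at $\xi$. The products of $s$ with the monomials of degree $l$ in $v_0,\dots,v_n$ lie in $B'$. By (3.1.1),
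$$\log\sup_{B'}|\Delta|\ge\rho k\,\psi_{W'}(\xi).$$

The Gauss point of the disc of radius $r$ about $\xi$ is a point of $X_x^{\rm an}$. So each $b\in B$ satisfies $\log|b|_{\xi,r}\le k'\psi_{W,r}(\xi)$. Bounding the Taylor coefficients of order at most $l$ gives
$$\log\sup_B|\Delta|\le\rho\Big(k'\psi_{W,r}(\xi)+l\log\frac1r\Big).$$

The two logarithms differ by at most $\operatorname{vol}_{k'}(\psi_{W'},\psi_W)$. Indeed, the two norms can be diagonalized simultaneously up to an arbitrarily small error. Since $B\subset B'$, the product of any $\rho$ of the diagonal ratios is at most the product of all of them.

Divide by $\rho k$ and let $k\to\infty$. We have $\rho\sim\epsilon^nk^n/n!$, and the normalized volumes tend to the energy. This gives the stated bound for $\psi_{W'}(\xi)$. Now take the supremum over $W'$. ∎

**4.3 Corollary.** *Let $Z\subset S^{\rm an}$ contain the image $x_0$ of $\xi_0$. Suppose that*
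$$\inf_W\ \limsup_{x\to x_0,\ x\in Z}D_W(x)=0,$$
*where $x=x_0$ is allowed. Then the restriction of $\varphi$ to the preimage of $Z$ is continuous at $\xi_0$.*

*Proof.* Increasing $\psi_W$ decreases $D_W$, so we may assume $\psi_W\ge\psi_V$.

Given $\delta>0$, choose $r$ by (4.1) so that $\psi_{W,r}(\xi_0)\le\varphi(\xi_0)+\delta$ for all $W$. Next choose $\epsilon$ so that the first two terms in (4.2) add up to at most $\varphi(\xi_0)+2\delta$ at $\xi_0$, for all $W$. Finally choose $W$ so that the third term is less than $\delta$ near $x_0$ in $Z$.

Since $\psi_{W,r}$ is continuous at $\xi_0$, we get $\limsup\varphi\le\varphi(\xi_0)+3\delta$. Lower semicontinuity was shown in (3.4). ∎

## §5 The Kähler–Einstein Equation

We use two more results. Let $\psi$ be a continuous semipositive metric on $K_{X_x}$ and $h$ a continuous function. By [BGM22],
$$\frac d{dt}\Big|_{t=0}\operatorname{vol}(\psi+th,\psi)=\int h\operatorname{MA}(\psi).\tag{5.0.1}$$
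By [YuanZhang17], two continuous semipositive metrics with the same Monge–Ampère measure differ by a constant.

**5.1 Proposition.** *On every fiber $X_x^{\rm an}$ the metric $\varphi$ is the uniform limit of the $\psi_W$. It equals $A$ on the support of $\operatorname{MA}(\varphi)$.*

*Proof.* The numbers $E_x(\psi_W,\psi_V)$ form a bounded increasing net. By the cocycle property, $D_W(x)\to0$. So (4.3) applies with $Z$ a single point, and $\varphi$ is continuous on the fiber. By Dini's theorem the convergence is uniform. In particular $\varphi$ is semipositive.

Let $h=\max(\theta_\Lambda-\varphi,0)$, with $\theta_\Lambda$ as in (3.3). For $0\le t\le1$ we have $\varphi\le\varphi+th\le A$. A form bounded by $\varphi+th$ is therefore integral, by (2.1.1), and so is bounded by $\varphi$. Thus the two metrics have the same unit balls, and $\operatorname{vol}(\varphi+th,\varphi)=0$.

By (5.0.1), $h$ vanishes on the support of $\operatorname{MA}(\varphi)$. This holds for every $\Lambda$, so (3.3.1) gives $A\le\varphi$ there. ∎

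*Proof of (1.5).* The variety $Y$ descends to a finitely generated subring of its ground field. So it is a fiber of a family as in (1.1) with $\mathbf k=\mathbb Z$. By (5.1), $\varphi$ has the stated properties.

Suppose that $\psi$ has them too. If $\frac1m\log|U|\le\psi$, then the members of $U$ are integral, because $\psi\le A$. Hence $\psi\le\varphi$. On the support of $\operatorname{MA}(\psi)$ we have $\varphi\le A=\psi$. So (4.0.1) gives $E(\varphi,\psi)=0$.

For every continuous $h$, the function $t\mapsto\operatorname{vol}(\varphi+th,\psi+th)$ is nonnegative and vanishes at $t=0$. By (5.0.1), $\operatorname{MA}(\varphi)=\operatorname{MA}(\psi)$. So $\varphi-\psi$ is a constant, and the constant is zero. ∎

## §6 Proof of Theorem 1.1

**6.1 Lemma.** *If $\theta$ is a model metric on $K$ and $W$ is a system, then*
$$I_W(x)=\int_{X_x^{\rm an}}(\theta-\psi_W)\operatorname{MA}(\psi_W)$$
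*is continuous on $S^{\rm an}$.*

*Proof.* The metrics $\theta$ and $\psi_W$ come from $\mathbb Q$-line bundles $L'$ and $L$ on a common model. After blowing up $\bar S$ outside $S$ and taking the strict transform, the model is flat [RaynaudGruson71]. The Deligne pairings $\langle L',L,\dots,L\rangle$ and $\langle L,L,\dots,L\rangle$ then extend the same $\mathbb Q$-line bundle on $S$. The function $I_W$ is the difference of their model metrics [BoucksomEriksson21, §8]. ∎

**6.2 Proposition.** *The metric $\varphi$ is continuous on $X^{\rm an}$.*

*Proof.* Fix $x_0\in S^{\rm an}$ and $\delta>0$, and take $\theta$ from (2.4). Every $\psi_{W'}$ is at most $\theta$, so (4.0.1) gives $D_W\le I_W$ everywhere. By (6.1),
$$\limsup_{x\to x_0}D_W(x)\le I_W(x_0).$$
By (5.1), as $W$ increases the right side tends to $\int(\theta-\varphi)\operatorname{MA}(\varphi)$. On the support of this measure,
$$\theta\le A+\delta g(x_0)=\varphi+\delta g(x_0).$$
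So the integral is at most $\delta g(x_0)v$. Since $\delta$ is arbitrary, (4.3) applies with $Z=S^{\rm an}$. ∎

*Proof of (1.1).* Consider sections $w\in\mathcal W(m,a)$ with $a\le\epsilon m/2$. By (3.3) and (6.2), the sets
$$\big\{\tfrac1m\log|w|>\varphi-\epsilon/2\big\}$$
form an open cover of the compact set $\Sigma=\{g=1\}$. By (3.3) again, these sections have no common zero on $X$. Combining finitely many of them as in (3.4), we obtain a system $W$ with $a\le\epsilon m/2$ and $\psi_W\ge\varphi-\epsilon/2$ on $\Sigma$.

Replace $W$ by $W^jV$, with $j$ large. We then have $a<\epsilon m$ and $\psi_W\ge\varphi-\epsilon$ on $\Sigma$, and $W$ defines a closed embedding $X\subset S\times\mathbb P^N$. Let $\bar X$ be the closure of $X$ in $\bar S\times\mathbb P^N$, and put
$$K_\epsilon=\frac1m\big(\mathcal O(1)-aH\big).$$
This extends $K$, its metric is $\psi_W$, and $K_\epsilon+\epsilon H$ is ample.

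We have $\varphi-\epsilon g\le\psi_W\le\varphi$ where $g=1$. Rescaling absolute values gives the same where $g>0$. Where $g=0$ we have $\psi_W=\varphi$, by (2.1.2). ∎

*Proof of (1.2).* At a valued point $x$, give $\lambda$ the Deligne pairing of $n+1$ copies of the continuous semipositive metric $\varphi$. This depends only on $X_x$.

Flatten the model of (1.1) by a blowup of $\bar S$ outside $S$, and put $\lambda_\epsilon=\langle K_\epsilon,\dots,K_\epsilon\rangle$. Its metric differs from the canonical one by $(n+1)E_x(\varphi,\varphi_\epsilon)$, which lies between $0$ and $(n+1)v\epsilon g(x)$. Moreover,
$$\lambda_\epsilon+(n+1)v\epsilon H=\langle K_\epsilon+\epsilon H,\dots,K_\epsilon+\epsilon H\rangle.$$
This is nef, since its degree on a complete curve is an intersection number of nef divisors. As $v$ is bounded on $S$, we conclude by decreasing $\epsilon$. ∎

*Proof of (1.3).* Let $\bar S$ be the spectrum of the ring of integers of $F$, or the projective curve with function field $F$. Choose $\partial$ so that $Y$ extends to a smooth canonically polarized family over $S$.

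By (1.1), the canonical metrics are uniform limits of the metrics of relatively ample models, all of which agree over $S$. The Kähler–Einstein metrics on $K_Y$ have positive curvature. This proves (1).

In case (2), the height of a subvariety $Z$ with closure $\bar Z$ is $\lim_{\epsilon\to0}(K_\epsilon^{\dim Z+1}\cdot\bar Z)$. Adding $\epsilon H$ to $K_\epsilon$ changes this intersection number by $O(\epsilon)$ and makes it positive. ∎

## §7 Relations to Stable Reduction

**7.1 Proposition.** *Let $Y$ be smooth and projective over a valued field $\Omega$. Suppose that it has a projective model $\mathcal Y$ over $\Omega^\circ$ which is étale locally of the form $y_0\cdots y_i=\pi$ in $\mathbb A^{n+1}$, with $0<|\pi|<1$. Then the integral forms of degree $m$ are exactly the sections of $\omega_{\mathcal Y/\Omega^\circ}^{\otimes m}$.*

*Proof.* As in (2.1.2), an integral form has norm at most one at every point specializing to the smooth locus. The special fiber is reduced and its smooth locus is dense, so the form extends to $\mathcal Y$.

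Conversely, let $s$ be a section on $\mathcal Y$ and let $u$ be a disc. Extend $\Omega'$ and move the center of the disc to its Gauss point. The norm of $u^*s$ is then attained at the origin, and $u$ induces a morphism $\operatorname{Spec}{\Omega'}^\circ[[z]]\to\mathcal Y$. This lifts to an étale chart.

The pullbacks of $y_0,\dots,y_i$ divide $\pi$, so each is a constant times a unit of ${\Omega'}^\circ[[z]]$. Their logarithmic differentials therefore have integral coefficients. The same holds for the generator
$$\frac{dy_1}{y_1}\wedge\dots\wedge\frac{dy_i}{y_i}\wedge dy_{i+1}\wedge\dots\wedge dy_n$$
of $\omega_{\mathcal Y/\Omega^\circ}$, and hence for $s$. ∎

Thus, when a semistable model has a relative canonical model, $\varphi$ is the metric of its canonical sheaf. This covers curves of genus at least two. It also covers canonically polarized varieties over function fields of curves in characteristic zero.

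**7.2 Remark.** Theorem (1.1) does not assert that the boundary fibers of $\bar X$ are semi log canonical, or that $K_\epsilon$ is the canonical sheaf of $\bar X$. It shows that the metric which a stable model should define always exists, is continuous in families, and is semipositive. We do not know whether $\varphi$ is always a model metric, that is, whether one can take $\epsilon=0$ in (1.1.2).
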